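\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\pl}{\mathsf{PL}}
\newcommand{\TopO}{\mathrm{Top}/\mathrm{O}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\disp}{disp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Decomposable Quasiconformal Maps of Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a quasiconformal mapping between Riemannian manifolds of dimension \(n\ge3\), \(n\ne4\), is a composition of mappings of arbitrarily small conformal distortion if and only if it is isotopic to a diffeomorphism. The manifolds need not be compact, and the bound on the number of factors does not depend on them. In every dimension, four included, one factorization below a dimensional threshold yields factorizations of arbitrarily small distortion.
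\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to decide which quasiconformal mappings between Riemannian manifolds are compositions of nearly conformal ones. McMillan \cite{McM} recently proved that some are not. He showed that nearly conformal mappings of closed manifolds are limits of piecewise linear (\(\pl\)) homeomorphisms, and deduced that \(S^3\times S^{n-3}\) has an indecomposable self-map for each \(n\ge5\).

We find the exact obstruction in all dimensions other than four. It lies in the smooth category, not the \(\pl\) category, and it is purely topological: no amount of analytic irregularity prevents a factorization.

We use the terminology of \cite{McM}. The linear dilatation of \(f\) is written \(K(f)\). A \emph{\(K\)-small factorization} is an expression \(f=f_r\circ\dots\circ f_1\) by homeomorphisms between smooth Riemannian manifolds with each \(K(f_i)\le K\). The mapping \(f\) is \emph{tame} if it has such a factorization for every \(K>1\). Manifolds have no boundary, and need not be compact or complete.

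\subsection{History}

In the plane, tameness follows from the measurable Riemann mapping theorem \cite{Ahl}. The question in higher dimensions goes back to Gehring \cite{Geh87}.

The earlier positive results concern special mappings, or allow an exceptional set. Fletcher and Markovic \cite{FM} factored \(C^1\) diffeomorphisms of spheres, and Fletcher and Vellis \cite{FV} factored certain multitwists. David, Romney and Schul \cite{DRS} factored a bilipschitz embedding of a cube off a set of small measure, with a number of factors depending on that measure.

On the negative side, He and Liu \cite{HL} showed that the dilatations of the factors cannot always be made to multiply to \(K(f)\), and \cite{McM} gave mappings that are not tame. That paper asks whether quasiconformal mappings of the open ball into \(\R^n\) are tame. It also conjectures that manifolds with a tame atlas are the same as \(\pl\) manifolds.

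\subsection{The characterization of tame mappings}

\begin{theorem}\label{main}
For each \(n\ge3\) there is \(K_0>1\) with the following property. For a quasiconformal homeomorphism \(f\colon M\to N\) of Riemannian \(n\)-manifolds, consider the conditions:
\begin{enumerate}
\item[(a)] \(f\) is tame;
\item[(b)] \(f\) has a \(K_0\)-small factorization;
\item[(c)] \(f\) is isotopic, through homeomorphisms, to a diffeomorphism.
\end{enumerate}
If \(n\ne4\), these conditions are equivalent. When they hold, \(f\) has a \(K\)-small factorization whose length is bounded in terms of \(n\), \(K(f)\) and \(K\) alone.

If \(n=4\), then \textup{(a)} and \textup{(b)} are equivalent, and they imply \textup{(c)}.
\end{theorem}

The implication from (b) to (c) is a short mollification argument, in the tradition of Shikata \cite{Shi} and Karcher \cite{Kar}. The substance of the theorem is the construction of factorizations.

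\subsection{Indecomposable mappings and tame manifolds}

For \(n\ge5\), pulling back the smooth structure of \(N\) gives a class \([f]\in[M,\TopO]\). It vanishes exactly when (c) holds; see Section~\ref{sec:top}.

\begin{corollary}
Let \(n\ge5\). A quasiconformal homeomorphism \(f\) is tame if and only if \([f]=0\). In particular:
\begin{enumerate}
\item For \(n=5,6\), the only obstruction is the Kirby--Siebenmann class in \(H^3(M;\Z/2)\) used in \cite{McM}.
\item For each \(n\ge7\), there are \(\pl\) homeomorphisms of closed manifolds that are not tame.
\item A closed manifold \(M\) is the domain of a quasiconformal homeomorphism that is not tame if and only if \([M,\TopO]\ne0\).
\end{enumerate}
\end{corollary}

\begin{proof}
The only nonzero homotopy group of \(\TopO\) below degree \(7\) is \(\pi_3=\Z/2\), which gives (1). For (2), take a piecewise smooth homeomorphism from \(S^7\) to an exotic sphere, and multiply by the identity of \(T^{n-7}\). For (3), every class is represented by a homeomorphism. This can be approximated by quasiconformal homeomorphisms \cite{Sul,TV81}, and close homeomorphisms are isotopic \cite{EK}.
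\end{proof}

The question and the conjecture of \cite{McM} are settled as follows.

\begin{corollary}\label{ball}
For \(n\ge3\), \(n\neq4\), every quasiconformal embedding of the open ball in \(\R^n\) is tame. Every quasiconformal homeomorphism of \(3\)-manifolds is tame.
\end{corollary}

\begin{proof}
The ball is contractible, and (c) always holds in dimension three.
\end{proof}

\begin{corollary}
Every closed topological manifold of dimension \(n\ge5\) has an atlas with tame transition maps. Hence, in each such dimension, there are tame quasiconformal manifolds with no \(\pl\) structure.
\end{corollary}

\begin{proof}
Take a finite atlas with locally quasiconformal transitions \cite{Sul,TV81}. Restrict its charts to coordinate balls so small that, whenever two of them meet, their closures lie in the domains of both original charts. Each new transition map is a restriction of a quasiconformal embedding of a ball, so it is tame by Corollary~\ref{ball}. Closed manifolds with no \(\pl\) structure exist in each of these dimensions \cite{KS}.
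\end{proof}

\subsection{Structure of paper}

Sections~\ref{sec:qc} and~\ref{sec:top} collect the analytic and topological background.

A quasiconformal map can be deformed at bounded cost so as to be correct outside a thin set. The difficulty in repeating this is that the cost accumulates at points which stay in the thin sets for a long time. Section~\ref{sec:steer} supplies the remedy: on a thin set, any conformal structure can be moved close to any other. Section~\ref{sec:scales} smooths a quasiconformal map at all scales with uniform bounds. Section~\ref{sec:local} combines the two into a local factorization theorem, in which a fixed stock of factors is reused infinitely often. Theorem~\ref{main} is proved in Section~\ref{sec:global}.

\subsection{Discussion}

We do not prove that (c) implies (a) in dimension four. The topological facts of Section~\ref{sec:top} are unavailable there, and they are the only place where \(n\neq4\) is used.

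The stronger assertion that all quasiconformal homeomorphisms of closed \(4\)-manifolds are tame would imply the smooth Schoenflies conjecture. Indeed, let \(W\) be one side of a smooth \(3\)-sphere in \(S^4\). By Gehring's Schoenflies theorem \cite{Geh67}, \(W\) capped by a ball is quasiconformally equivalent to \(S^4\). By Theorem~\ref{main} it would be diffeomorphic to \(S^4\), and \(W\) would be a ball by the disc theorem.

The bound on the number of factors comes from compactness and is not explicit. As in \cite{McM}, the intermediate spaces are Riemannian manifolds; we do not claim that those in Corollary~\ref{ball} are Euclidean domains.

\section{Quasiconformal mappings}\label{sec:qc}

\subsection{Conventions and standard facts}

We write \(B_t=B(0,t)\subset\R^n\), and \(X^a\) for the open \(a\)-neighborhood of \(X\). The \emph{displacement} of a map is \(\disp(e)=\sup|e(x)-x|\). A homeomorphism is \emph{supported in} \(U\) if it is the identity off \(U\). A smooth isotopy with support in an open ball or cube is understood to have compact support there.

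We use the following facts about \(K\)-quasiconformal embeddings, on balls well inside the domain \cite{GMP,Geh73}. They are uniformly quasisymmetric. After normalization they form an equicontinuous family with quasiconformal limits. Their Jacobians are uniformly \(A_\infty\) weights. As \(K\to1\), their limits are M\"obius transformations. In particular, if \(K\) is close to \(1\), then on balls sufficiently far inside the domain they are, after normalization, as close to similarities as we wish.

Two quasiconformal maps that agree on a set have the same derivative almost everywhere on it.

\subsection{Conformal structures}

Let \(\cC\) be the space of positive definite symmetric matrices of determinant one. An invertible matrix acts by \(A^*\xi=|\det A|^{-2/n}A^T\xi A\). If \(s_1\ge\dots\ge s_n\) are the square roots of the eigenvalues of \(\nu^{-1}\xi\), put
\[ \Delta(\xi,\nu)=\log(s_1/s_n). \]
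This is an invariant metric. Its closed ball \(\cC_D\) of radius \(D\) about \(I\) is compact, and is preserved by normalized convex combinations.

A \emph{structure} is a function \(\mu\) with values in \(\cC\). Its pullback is \(\psi^*\mu(x)=D\psi(x)^*\mu(\psi(x))\). A quasiconformal map \(G\) has the structure \(\mu_G=G^*I\), and
\[ \mu_{G\circ\psi}=\psi^*\mu_G,\qquad \log K(G'\circ G^{-1})=\operatorname*{ess\,sup}\Delta(\mu_G,\mu_{G'}). \]
An \emph{\(\epsilon\)-chain} is a finite sequence of quasiconformal maps, with a common domain and image, in which consecutive structures are within \(\epsilon\) almost everywhere. The quotients of consecutive maps are then \(e^\epsilon\)-quasiconformal.

\subsection{Thin sets}

For a bounded open set \(U\), put \(\rho_U(x)=\dist(x,\R^n\setminus U)\). An open set \(E\subset U\) is \emph{\(\theta\)-thin in \(U\)} if it occupies at most the fraction \(\theta\) of every ball \(B(x,\rho_U(x)/2)\). For small \(\theta\) this gives
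\[ \rho_E\le C\theta^{1/n}\rho_U,\qquad |E|\le C\theta|U|. \]
A structure is \emph{\(L\)-regular on \(U\)} if its local Lipschitz constant is at most \(L/\rho_U\). Passing to a sufficiently thin subset makes this constant as small as we like.

\begin{lemma}\label{between}
For each \(\theta'>0\) there is \(\theta>0\) such that, if \(E\) is \(\theta\)-thin in \(U\), some open \(V\) is \(\theta'\)-thin in \(U\) and contains \(E\) as a \(\theta'\)-thin subset.
\end{lemma}

\begin{proof}
Assume \(\theta'\) is small. Let \(V\) be the union of the balls \(B(y,t)\), with \(t\le\rho_U(y)/10\), in which \(E\) has density greater than \(4^{-n}\theta'\). It contains \(E\), and by the maximal inequality it is \(C\theta/\theta'\)-thin in \(U\). For \(x\in V\), the ball \(B(x,2\rho_V(x))\) satisfies the size restriction but is not contained in \(V\). So \(E\) has density at most \(4^{-n}\theta'\) in it.
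\end{proof}

We also use Whitney regularization. If \(|Dh|\le\gamma/\rho_U\), a Whitney partition of unity gives a smooth \(\bar h\), depending linearly on \(h\), with \(|\bar h-h|\le C\gamma\) and \(|D^j\bar h|\le C\gamma\rho_U^{-j}\) for \(j=1,2\).

\section{Smoothing homeomorphisms}\label{sec:top}

\subsection{Classical results}

The first result is the deformation theorem of Edwards and Kirby \cite[Theorem 5.1]{EK}. The form below follows by applying it to a periodic cover by small balls, one disjoint subfamily at a time. The last assertion comes from the continuity of their construction.

\begin{theorem}\label{EK}
Given \(a,\eta'>0\), there is \(\eta>0\) as follows. Let \(X,Z\subset\R^n\) be closed, and let \(e\colon X^a\to\R^n\) be an embedding with \(\disp(e)\le\eta\) that is the identity on \(X^a\cap Z^a\). Then \(e\) agrees on \(X\) with a homeomorphism \(u=u_1\circ\dots\circ u_c\) of displacement at most \(\eta'\), where \(c=c(n)\). Each \(u_i\) is supported in a disjoint union of balls of the cover, contained in \(X^a\setminus Z\). The moduli of continuity of \(u_i^{\pm1}\) are controlled by those of \(e^{\pm1}\).
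\end{theorem}

The second is smoothing theory \cite[Essays I, IV, V]{KS}.

\begin{theorem}\label{KS}
Let \(V\) be a smooth manifold of dimension \(n\ge5\), and \(Z\) a closed subpolyhedron. Smooth structures on \(V\) that agree with the given one near \(Z\) are classified, up to concordance relative to \(Z\), by \([V \operatorname{rel} Z,\TopO]\). Concordant structures are related by an isotopy that is fixed near \(Z\) and is smaller than any prescribed positive continuous function. The homotopy groups of \(\TopO\) are finite, and it is \(2\)-connected.
\end{theorem}

In dimension three, any two such structures are related by such an isotopy \cite{Moi,Mun,Ham}. Finally, for \(n\ne4\), the compactly supported diffeomorphisms of an open \(n\)-ball fall into finitely many smooth isotopy classes \cite{Cerf68,Cerf70,KM}.

For the rest of this section \(n\ne4\). The first assertion of the next lemma is well known; compare \cite{Mul}.

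\begin{lemma}\label{approx}
Let \(u\) be a homeomorphism with compact support in an open ball or cube \(Q\). Then \(u\) is a uniform limit of diffeomorphisms that are smoothly isotopic to the identity with support in \(Q\). If \(u\) is a smooth embedding near a smaller concentric closed cube \(Q^-\), these can be chosen equal to \(u\) on \(Q^-\).
\end{lemma}

\begin{proof}
By the Alexander trick, the structure pulled back by \(u\) is concordant to the standard one relative to the complement of \(Q\). In the second case it is also concordant relative to \(Q^-\), because the annulus modulo its boundary is homotopy equivalent to \(S^n\vee S^1\) and \(\pi_1(\TopO)=0\). Theorem~\ref{KS}, or its three-dimensional version, gives an approximating diffeomorphism \(v\). To make its isotopy class trivial, compose with a copy of \(v^{-1}\) scaled into a tiny ball away from \(Q^-\).
\end{proof}

\subsection{Approximations with bounded geometry}

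Fix an embedding \(f\colon B_4\to\R^n\), and put \(\omega=\diam f(B_1)\). A smooth embedding \(g\) is \emph{\(L\)-bounded} on a set if there
\[ |Dg|,\ |D^2g|\le L\omega,\qquad |(Dg)^{-1}|\le L/\omega. \]
The same term is used at other scales after rescaling. A smooth isotopy \(v_t\) of the identity is \emph{bounded} by a constant if that constant bounds \((Dv_t)^{-1}\) and the first two derivatives in \((x,t)\).

The next lemma uses the method of finite lists and colors of Tukia and V\"ais\"al\"a \cite{TV82}, together with the finiteness statements above.

\begin{lemma}\label{simplify}
Given \(K,a,\eta'\), there is \(\eta>0\), and for each \(L\) an \(L'\), as follows. Let \(f\colon B_4\to\R^n\) be \(K\)-quasiconformal and \(Z\) closed. Let \(g\colon B_3\to f(B_4)\) be a smooth embedding that is \(L\)-bounded on \(Z^a\cap B_3\) and has \(\disp(f^{-1}g)\le\eta\). Then there is a diffeomorphism \(v\) such that
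\begin{itemize}
\item \(v\) fixes \(Z\) pointwise and \(\disp(v)\le\eta'\);
\item \(v\) is smoothly isotopic to the identity with support in \(B_2\);
\item \(g\circ v\) is \(L'\)-bounded on \(B_1\).
\end{itemize}
If \(g\) is \(L_*\)-bounded on all of \(B_3\), the isotopy can be bounded in terms of \(K,a,\eta',L,L_*\), while \(L'\) remains independent of \(L_*\).
\end{lemma}

\begin{proof}
Assume \(\eta'\) is small, and normalize \(f(0)=0\) and \(\omega=1\). After enlarging \(Z\) to a union of grid cubes and decreasing \(a\), only finitely many \(Z\) need be considered. Fix one.

By compactness, the maps \(g\) split into finitely many classes with the following two properties. Within a class, quotients have displacement at most \(3\eta\) on \(B_{5/2}\). Within a class, the maps are as \(C^1\)-close as we wish on \(Z^{3a/4}\cap B_{5/2}\). Choose a reference \(g_0\) in each class, and put
\[ e_g=\id+\chi\,(g^{-1}g_0-\id), \]
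where the cutoff \(\chi\) is \(0\) on \(Z^{a/4}\) and \(1\) off \(Z^{a/2}\). For small \(\eta\), this is an embedding of displacement at most \(3\eta\). The map \(g\circ e_g\) is uniformly bounded on \(B_{3/2}\), since it equals \(g_0\) off \(Z^{a/2}\) and is controlled by \(L\) on \(Z^{a/2}\).

Theorem~\ref{EK} extends \(e_g|_{B_{3/2}}\) to a homeomorphism \(u_g\) of small displacement, with compact support in \(B_2\setminus Z\). This step determines \(\eta\), independently of \(L\). All the \(u_g\) are smooth embeddings near a fixed polyhedron containing \(B_{5/4}\), \(Z\) and the complement of \(B_2\). Relative to it, the structures they pull back lie in finitely many concordance classes. Subdivide our classes accordingly and choose new references \(g_1\). By Theorem~\ref{KS}, \(u_gu_{g_1}^{-1}\) can be approximated by a diffeomorphism \(v_g\), compactly supported in \(B_2\setminus Z\), that equals \(e_ge_{g_1}^{-1}\) on \(e_{g_1}(B_{5/4})\). There \(g\circ v_g\) is uniformly bounded.

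Subdivide once more by the smooth isotopy class of \(v_g\) in \(B_2\), and choose references \(g_2\). Then \(v=v_gv_{g_2}^{-1}\) has the required properties.

For the last assertion, choose a finite \(C^1\)-net \(\{g_j\}\) on \(B_{5/2}\) among the \(L_*\)-bounded maps. Apply the first part to each \(g_j\), with \(Z\) replaced by the closure of \(Z^{a/2}\), to obtain \(v_j\). For \(g\) near \(g_j\), let \(w=\id+\chi(g^{-1}g_j-\id)\), where now \(\chi\) is compactly supported in \(B_2\setminus Z\) and equals \(1\) on \(B_{3/2}\setminus Z^{a/2}\). Take \(v=wv_j\). On \(B_1\setminus Z^{a/2}\) we have \(gv=g_jv_j\), and on \(B_1\cap Z^{a/2}\) the map \(gv=gw\) is controlled by \(L\). The linear isotopy of \(w\) and the finitely many isotopies of the \(v_j\) are bounded.
\end{proof}

\subsection{Iteration over colors}\label{colors}

Suppose a region is covered by the balls \(B_{1/2}\) of charts \(B_4\) with uniformly \(C^2\)-bounded transitions. Suppose the charts are divided into \(c(n)\) colors, with charts of one color disjoint. Apply Lemma~\ref{simplify} to one color at a time, taking for \(Z\) the balls \(B_1\) already treated, slightly shrunk at each step. Since \(\eta\) does not depend on \(L\), the displacement thresholds can be chosen backwards and the bounds forwards.

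The conclusion is that, given \(K\) and \(\eta_1\), there are \(\eta\) and \(L_1\) such that any smooth approximation to \(f\) with displacement at most \(\eta\) can be isotoped to an \(L_1\)-bounded one with displacement at most \(\eta_1\). If the original approximation is bounded, so is the isotopy. We may omit charts in a region where the approximation is already bounded, by including that region in \(Z\); its bound then enters \(L_1\).

\section{Conformal structures on thin sets}\label{sec:steer}

This section is valid in every dimension \(n\ge3\).

\begin{proposition}\label{steer}
Given \(D\) and \(0<\delta<1\), there is \(A_0\ge1\), and for each \(L\) a \(\theta>0\), as follows. Let \(E\) be \(\theta\)-thin in \(U\). To each pair \(\mu,\nu\) of \(L\)-regular structures \(U\to\cC_D\) one can assign a bilipschitz homeomorphism \(\psi=\psi[\mu,\nu]\), supported in \(U\), such that:
\begin{enumerate}
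\item \(\Delta(\psi^*\mu,\nu)\le\delta\) on \(E\);
\item \(\Delta(\psi^*\mu,\nu)\le n\Delta(\mu,\nu)+\delta\) almost everywhere on \(U\);
\item if \(\psi'=\psi[\mu',\nu']\), then almost everywhere on \(U\),
\[ \Delta(\psi^*\mu,\psi'^*\mu')\le A_0\bigl(\Delta(\mu,\mu')+\Delta(\nu,\nu')\bigr)+\delta; \]
\item the pullback by \(\psi\) of any \(L\)-regular structure \(U\to\cC_D\) is \(1\)-regular on \(E\);
\item \(\psi[\nu,\nu]=\id\).
\end{enumerate}
\end{proposition}

The map \(\psi\) will be a composition of small perturbations of two kinds. We first construct the vector fields behind them.

\subsection{Two kinds of vector field}

The following proof combines positivity with a weak type estimate, a device used by De Philippis and Rindler \cite{DPR}. Related constructions of fields with large divergence on small sets appear in \cite{DMM,Slu}.

\begin{lemma}\label{div}
Let \(X\subset B_6\) be measurable, with \(|X\cap B_1|\le|B_1|/2\). There is a Lipschitz vector field \(w\) vanishing off \(B_6\), with \(|Dw|\le C(n)\), such that \(\dv w\ge\mathbf 1_{B_1}\) almost everywhere on \(X\).
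\end{lemma}

\begin{proof}
The divergences of the fields with \(|Dw|\le C\) form a weak-\(*\) compact convex subset of \(L^\infty(X)\). If none of them works, separation gives a nonnegative \(h\in L^1\), vanishing off \(X\), with \(\int h\dv w<\int_{B_1}h\) for all these fields. By Hahn--Banach, \(\nabla h=\dv\varsigma\) in \(B_6\) for a matrix measure \(\varsigma\) with \(\|\varsigma\|<C^{-1}\int_{B_1}h\).

Let \(\phi\ge0\) be a radial mollifier supported in \(B_3\), with \(\phi\ge c>0\) on \(B_2\). Let \(\mathcal N\) be the fundamental solution of the Laplacian. The field \(k=\nabla(\mathcal N-\mathcal N*\phi)\) is supported in \(B_3\), so on \(B_1\),
\[ h-\phi*h=\sum_{i,j}\partial_jk_i*\varsigma_{ij}. \]
The right side is a Calder\'on--Zygmund operator applied to \(\varsigma\). Its weak type estimate, applied after mollifying, gives
\[ t\,\bigl|\{x\in B_1:|h-\phi*h|\ge t\}\bigr|\le C'\|\varsigma\|. \]
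On \(B_1\setminus X\) we have \(h=0\) and \(\phi*h\ge c\int_{B_1}h\). Hence \(\frac c2|B_1|\int_{B_1}h\le C'\|\varsigma\|\), which is false for large \(C\).
\end{proof}

For a large constant \(C_0=C_0(n)\) and a unit vector \(e\), define
\begin{align*}
\cY_{\rm tr}&=\{Y\in\R^{n\times n}: |Y|\le C_0,\ \tr Y\ge1\},\\
\cY_e&=\{(p,\,p^2-\tfrac12)\otimes e:|p|\le2\}\subset\R^{2\times n}.
\end{align*}

\begin{lemma}\label{fields}
Let \(\cY\) be one of these sets, and \(\gamma>0\). If \(E\) is sufficiently thin in \(U\), there is a Lipschitz map \(w\), vanishing off \(U\), with \(|w|\le\gamma\rho_U\) and \(|Dw|\le C_0\). On \(E\) it is smooth and satisfies
\[ \dist(Dw,\cY)\le\gamma,\qquad |D^2w|\le\gamma/\rho_E. \]
\end{lemma}

\begin{proof}
For \(\cY_{\rm tr}\), use Lemma~\ref{between} to find \(U\supset V_1\supset V_2\supset E\), each very thin in the preceding one. Cover \(V_1\) by balls \(B(y,\rho_{V_1}(y)/20)\) whose sixfold dilates have bounded overlap. Apply Lemma~\ref{div} in each, with \(X\) given by \(V_2\), and add the fields. The sum \(w_0\) has \(|w_0|\le C\rho_{V_1}\) and \(|Dw_0|\le C\), and \(\dv w_0\ge1\) almost everywhere on \(V_2\).

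On each Whitney cube of \(V_2\), convolve \(w_0\) at \(\gamma'\) times the side length, and patch by a partition of unity. The resulting \(w\) has derivative within \(C\gamma'\) of an average of values of \(Dw_0\) on \(V_2\), and \(|D^2w|\le C(\gamma')/\rho_{V_2}\). As \(\cY_{\rm tr}\) is convex, the claims follow on choosing first \(\gamma'\) and then the thinness.

For \(\cY_e\), choose smooth functions \(\chi_j\) with \(\sum\chi_j^2=1\) on \(U\). Arrange that \(\chi_j\) is supported where \(\rho_U\) is comparable to \(4^{-j}\), that its \(i\)th derivatives are \(O(4^{ij})\), and that only consecutive supports meet. For large \(T\), put
\[ p(x)=\sum_j\chi_j(x)\cos(4^jT\,e\cdot x). \]
Both \(p\) and \(p^2-\frac12\) are sums of slowly varying amplitudes times cosines of frequency comparable to \(T/\rho_U\). Define the two components of \(w\) by replacing each cosine by its primitive in the direction \(e\). Then
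\[ |w|\le C\rho_U/T,\qquad Dw=(p,p^2-\tfrac12)\otimes e+O(1/T),\qquad |D^2w|\le CT/\rho_U. \]
Choose first \(T\) and then the thinness.
\end{proof}

\subsection{A finite-dimensional control problem}

Lemma~\ref{fields} tells us only that \(Dw\) is near \(\cY\). We therefore need a procedure that succeeds for every value in \(\cY\). The rank-one concavity used below is the phenomenon discovered by Iwaniec for the linear dilatation \cite{Iwa}. The correction by a second harmonic is modeled on Kuiper's corrugations \cite{Kui}.

\begin{lemma}\label{control}
Given \(D\) and \(\delta\), there are sets \(\cY_1,\dots,\cY_J\) of the above kinds and smooth, compactly supported, matrix-valued functions \(P_1,\dots,P_J\) on \(\cC\times\cC\), as follows. Each \(P_k\) vanishes near the diagonal, and \(C_0|P_k|\le\frac12\). For \(\xi_0,\nu\in\cC_D\), define
\begin{equation}\label{recursion}
\xi_k=\bigl(I+P_k(\xi_{k-1},\nu)Y_k\bigr)^*\xi_{k-1}.
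\end{equation}
\begin{enumerate}
\item If \(Y_k\in\cY_k\) for all \(k\), then \(\Delta(\xi_J,\nu)\le\delta/2\).
\item If \(Y_k\in\cY_k\) for \(k<j\), \(|Y_j|\le C_0\), and \(Y_k=0\) for \(k>j\), then \(\Delta(\xi_J,\nu)\le n\Delta(\xi_0,\nu)+\delta/2\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(\varphi\) be smooth, even and convex, zero on \([-\delta/8,\delta/8]\), with \(\varphi''>0\) elsewhere. With \(s_i\) as in the definition of \(\Delta\), put
\[ \Phi(\xi,\nu)=\min_c\sum_i\varphi(\log s_i-c). \]
Where \(\Phi>0\), the minimum is nondegenerate, so \(\Phi\) is smooth. Moreover
\begin{equation}\label{compare}
\varphi(\Delta/2)\le\Phi\le n\varphi(\Delta/2)\le\varphi(n\Delta/2).
\end{equation}
At a pair with \(\Phi>0\), expand
\[ \Phi((I+H)^*\xi,\nu)=\Phi(\xi,\nu)+\langle\Gamma,H\rangle+\mathcal Q(H)+O(|H|^3), \]
with \(\mathcal Q\) quadratic. We claim that either \(\Gamma\) is invertible, or there are vectors \(a,e\) with
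\begin{equation}\label{concave}
\Gamma e\ne0,\qquad \langle\Gamma,a\otimes e\rangle=0,\qquad \mathcal Q(a\otimes e)<0.
\end{equation}

The claim is invariant under linear changes of coordinates. So let \(\nu=I\) and \(\xi=S^2\), where \(S=\diag(s_i)\). Then \(\Gamma=\diag(\Gamma_i)\), with \(\Gamma_i=\varphi'(\log s_i-c)\) at the minimizing \(c\). These numbers have sum zero, so \(\Gamma_1>0>\Gamma_n\).

Suppose \(\Gamma_j=0\). Then \(s_1>s_j>s_n\). Choose \(u=u_1e_1+u_ne_n\) with
\[ \Gamma_1u_1^2/s_1=-\Gamma_nu_n^2/s_n=1, \]
and perturb \(S\) to \(S+t(e_j+\tau u)\otimes(e_j-\tau u)\). Only the singular values with indices \(1,j,n\) change. For \(i=1,n\), second order perturbation of the eigenvalues of \(S^TS\) gives
\[ \log s_i(t)=\log s_i-\frac{t\tau^2u_i^2}{s_i}+\frac{t^2\tau^2u_i^2}{s_i(s_i+s_j)}+O(t^2\tau^4)+O(t^3). \]
The index \(j\) contributes only \(O(t^3)\) to \(\Phi\), since \(\varphi\) vanishes to infinite order at \(\log s_j-c\). Keeping \(c\) fixed, we find that the change in \(\Phi\) is at most
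\[ t^2\tau^2\Bigl(\frac1{s_1+s_j}-\frac1{s_n+s_j}\Bigr)+O(t^2\tau^4)+O(t^3). \]
For small \(\tau\), this proves \eqref{concave} with \(a=S^{-1}(e_j+\tau u)\) and \(e=e_j-\tau u\). We may rescale \(e\) to have length one.

We now define a move near each pair with \(\Phi>0\). Let \(0\le\zeta\le1\) be a cutoff supported near the pair, and let \(t>0\) be small.

If \(\Gamma\) is invertible, take \(P=-t\zeta\,\Gamma^{-T}\). For \(Y\in\cY_{\rm tr}\), the change in \(\Phi\) is at most \(-t\zeta+O(t^2\zeta^2)\).

Otherwise, keep \(e\) fixed. Since \(\Gamma e\neq0\), we can choose \(a\) and \(b\) smoothly on a neighborhood so that
\[ \langle\Gamma,a\otimes e\rangle=0,\qquad \langle\Gamma,b\otimes e\rangle=q:=-\mathcal Q(a\otimes e)>0. \]
Let \(P\) have columns \(t\zeta a\) and \(t^2\zeta^2b\). For \(Y\in\cY_e\), the change in \(\Phi\) is
\[ t^2\zeta^2\bigl(q(p^2-\tfrac12)-qp^2\bigr)+O(t^3\zeta^3)=-\tfrac12qt^2\zeta^2+O(t^3\zeta^3). \]

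Thus, for small \(t\) and inputs in the relevant set, a move never increases \(\Phi\), and decreases it by at least a fixed multiple of \(t^2\) where \(\zeta=1\).

Consider the compact set of pairs with \(\nu\in\cC_D\) and \(\varphi(\delta/4)\le\Phi\le n\varphi(D)\). Cover it by the interiors of finitely many sets \(\{\zeta=1\}\). Performing all the corresponding moves once displaces \(\xi\) by \(O(t)\). So, for small \(t\), it decreases \(\Phi\) by a definite amount from any starting point in the compact set. Repeat this list enough times to ensure \(\Phi\le\varphi(\delta/4)\). Then \eqref{compare} gives (1).

For (2), before step \(j\) the value of \(\Phi\) has not increased, so \eqref{compare} gives \(\Delta(\xi_{j-1},\nu)\le\max(n\Delta(\xi_0,\nu),\delta/4)\). For small \(t\), step \(j\) moves \(\xi\) by at most \(\delta/4\).
\end{proof}

\subsection{Proof of Proposition~\ref{steer}}

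Take \(J,P_k,\cY_k\) from Lemma~\ref{control}, and let \(\gamma\) be small. Below, constants in \(O(\gamma)\) depend only on \(n,D,\delta\). By Lemma~\ref{between}, for small \(\theta\) there are sets
\[ U\supset U_1\supset\dots\supset U_{J+1}=E, \]
each as thin as we wish in the preceding one. Arrange that \(L\)-regular structures on \(U\) are \(\gamma\)-regular on \(U_1\), and that \(\rho_{U_{k+1}}\le\gamma\rho_{U_k}\). Let \(w_k\) be given by Lemma~\ref{fields} for \(U_{k+1}\subset U_k\) and \(\cY_k\). These choices do not depend on \(\mu,\nu\).

Put \(\mu_0=\mu\), and suppose \(\mu_{k-1}\) is \(O(\gamma)\)-regular on \(U_k\). Let \(\bar P_k\) be the Whitney regularization of \(P_k(\mu_{k-1},\nu)\) on \(U_k\), and define
\[ \psi_k=\id+\bar P_kw_k,\qquad \mu_k=\psi_k^*\mu_{k-1}. \]
On \(U_k\) we have
\[ |\psi_k-\id|\le\gamma\rho_{U_k},\qquad D\psi_k=I+P_k(\mu_{k-1},\nu)Dw_k+O(\gamma). \]
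So \(\psi_k\) is a bilipschitz homeomorphism supported in \(U_k\). On \(U_{k+1}\), its second derivatives are \(O(\gamma)/\rho_{U_{k+1}}\). Hence \(\mu_k\) is \(O(\gamma)\)-regular there, and the induction continues.

Set \(\psi=\psi_1\circ\dots\circ\psi_J\). The same regularity estimate applies to any other \(L\)-regular structure, which gives (4). Assertion (5) holds because the \(P_k\) vanish on the diagonal.

For \(x\in U_k\), the values of \(\mu_{k-1}\) at \(x\) and at \(\psi_k(x)\) differ by \(O(\gamma)\). Therefore, almost everywhere, \(\psi^*\mu(x)\) is within \(O(\gamma)\) of the result of \eqref{recursion} with \(\xi_0=\mu(x)\), target \(\nu(x)\) and inputs \(Y_k=Dw_k(x)\). The input \(Y_k\) is within \(\gamma\) of \(\cY_k\) on \(U_{k+1}\), and vanishes almost everywhere off \(U_k\). So Lemma~\ref{control} gives (1) and (2). Finally, the result of \eqref{recursion} is Lipschitz in \((\xi_0,\nu)\), with a constant \(A_0\) depending only on \(n,D,\delta\). This gives (3). \qed

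\section{Smoothing at all scales}\label{sec:scales}

In this section and the next we assume that either \(n\ne4\), or \(K\le K_1\) for a sufficiently small absolute constant \(K_1>1\). Constants depend only on \(n\) and \(K\) unless indicated.

A family of cubes is \emph{packed}, with constant \(C\), if those contained in any ball of radius \(t\) have total measure at most \(Ct^n\). The side length of \(Q\) is \(\ell(Q)\), and
\[ \omega(x,s)=s^{-1}\diam f(B(x,s)). \]

\begin{proposition}\label{scales}
There are \(C,\lambda,\eta_0\) as follows. Let \(s_0\) be sufficiently small, and let \(f\colon B_4\to\R^n\) be a \(K\)-quasiconformal embedding with \(\disp(f)\le\eta_0s_0\). There is a smooth family \(f_s(x)\), for \(x\in B_3\) and \(0<s<1/10\), such that:
\begin{enumerate}
\item \(\disp(f^{-1}f_s)\le C\min(s,s_0)\). Also \(f_s(x)=x\) if \(s\ge2s_0\), or if \(f\) is the identity on \(B(x,Cs_0)\).
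\item The first and second derivatives in \((x,s)\) are bounded by \(C\omega\) and \(C\omega/s\), and \(\det Df_s\ge\omega^n/C\), where \(\omega=\omega(x,s)\).
\item For each \(\alpha>0\) there is a family \(\cS\) of \(\lambda\)-adic cubes, packed with a constant \(C_\alpha\), such that
\[ |Df_s(x)^{-1}Df_{s'}(x)-I|\le\alpha \]
whenever \(s'<s\) and no cube of \(\cS\) containing \(x\) has side in \([\lambda^{-2}s',\lambda^2s]\). Moreover \(Df_s\to Df\) almost everywhere as \(s\to0\).
\end{enumerate}
If \(K\) is close to \(1\), the dilatations of all the \(f_s\) can be made close to \(1\).
\end{proposition}

\subsection{Construction of the family}

Choose \(b=b(n)>0\) so that the \(3b\)-neighborhood of the boundary of the unit cube has measure at most \(1/2\). Choose an integer \(\lambda=\lambda(n)\) much larger than \(\sqrt n/b\). Cubes of level \(k\) are the half-open grid cubes of side \(\ell_k=s_0\lambda^{-k}\). Let \(\bar f_k\) be the convolution of \(f\) with a radial mollifier of radius \(\ell_k\). Put
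\[ \beta(Q)=\inf_{A\text{ affine}}\ \frac{\sup_{5Q}|f-A|}{\diam f(Q)}, \]
and call \(Q\) \emph{good} if \(\beta(Q)\le\beta_0\), where \(\beta_0\) is chosen last. On a good cube of level \(k\), the best affine map is uniformly nondegenerate after normalization, by quasisymmetry. Both \(\bar f_k\) and \(\bar f_{k+1}\) are then within \(C\beta(Q)\) of it in \(C^2(2Q)\).

We construct maps \(g_k=f_{\ell_k}\) and designate certain cubes as \emph{standard}, so that:
\begin{itemize}
\item \(g_k\) is \(L_1\)-bounded at scale \(\ell_k\), and \(\disp(f^{-1}g_k)\le\eta_1\ell_k\);
\item \(g_k=\bar f_k\) on each standard cube of level \(k\).
\end{itemize}
Start with \(g_0=\bar f_0\), with all cubes of level zero standard. For small \(\eta_0\), this map is \(C^1\)-close to the identity, and we interpolate linearly to the identity over \(s_0\le s\le2s_0\). The passage from level \(k\) to level \(k+1\) will have range \(O(\ell_k)\). It can therefore be performed on a decreasing sequence of balls that all contain \(B_3\), and we suppress these from the notation.

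Rescale so that \(\ell_k=1\). Let \(Q^-\) be the closed cube obtained by removing a layer of width \(b\) from \(Q\). Let \(W\) be the union of the closures of the good standard cubes and the cubes \(Q^-\) for good nonstandard \(Q\). Write \(W_t\) for the set of points at distance at least \(t\) from the complement of \(W\). The standard cubes of level \(k+1\) are, by definition, those contained in \(W_b\). We change the current map \(g\), initially \(g_k\), by four bounded isotopies.

\emph{Step 1.} In each good nonstandard cube, \(e=g_k^{-1}\bar f_k\) has small displacement. Theorem~\ref{EK} and Lemma~\ref{approx} give a diffeomorphism of small displacement that equals \(e\) on \(Q^-\) and is isotopic to the identity in the interior of \(Q\). Its isotopy can be taken uniformly bounded. Indeed, solve the problem for a finite \(C^1\)-net \(\{e_j\}\), and postcompose the solution for a nearby \(e_j\) with \(\id+\chi(ee_j^{-1}-\id)\), for a cutoff \(\chi\). After precomposing with these diffeomorphisms, \(g=\bar f_k\) on \(W\).

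\emph{Step 2.} Interpolate linearly from \(g\) to \(g+\chi(\bar f_{k+1}-\bar f_k)\), where \(\chi\) is supported in \(W_{b/10}\) and equals \(1\) on \(W_{b/5}\). This is a \(C^1\)-small change, after which \(g=\bar f_{k+1}\) on \(W_{b/5}\).

\emph{Step 3.} By Theorem~\ref{EK}, extend \(f^{-1}\bar f_{k+1}\) from \(W_{b/4}\) to a homeomorphism \(u'\) whose displacement tends to zero with \(\beta_0\). The map \(g^{-1}fu'\) has small displacement and is the identity on \(W_{b/4}\). Theorem~\ref{EK} writes it as a product of \(c(n)\) homeomorphisms, each supported in disjoint balls missing \(W_{b/3}\). The pieces in the individual balls form, up to translation, a precompact family. By Lemma~\ref{approx}, they can be approximated to any prescribed accuracy from a finite list of diffeomorphisms isotopic to the identity in those balls. Precompose \(g\) with the resulting product. For any prescribed \(\eta\), and \(\beta_0\) small enough, we obtain \(\disp(f^{-1}g)\le\eta/\lambda\).

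\emph{Step 4.} Apply Section~\ref{colors} at scale \(1/\lambda\), using only the charts that meet the complement of \(W_{b/2}\). These stay away from \(W_b\), and on \(W_{b/3}\) the map \(g=\bar f_{k+1}\) has a universal bound. The result is \(g_{k+1}\).

The constants are chosen in the following order. The thresholds of Theorem~\ref{EK} in Steps 1 and 3 determine \(\eta_1\). Section~\ref{colors} then determines \(\eta\) and \(L_1\). Finally we choose the accuracy in Step 3, then \(\beta_0\), then \(\eta_0\). In particular, \(L_1\) does not depend on the bounds for the intermediate isotopies, so the induction closes.

Concatenate the isotopies over \(\ell_{k+1}\le s\le\ell_k\), making each stationary near its ends. This gives (2) and the displacement bound in (1). Near a point where \(f\) is the identity on \(B(x,Cs_0)\), all cubes are good and standard, which gives the rest of (1).

If \(K\) is close to \(1\) and \(s_0\) is small, then \(f\) is close to a similarity on every \(5Q\). All cubes are good and standard, and only Step 2 occurs. This proves the last assertion of the proposition, and covers the case \(n=4\).

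\subsection{Packing}

It remains to prove (3). The argument is a corona decomposition; compare \cite{DRS} for bilipschitz maps.

Put \(\omega(Q)=\diam f(Q)/\ell(Q)\), so that \(\omega(Q)^n\) is comparable to \(|f(Q)|/|Q|\). Starting from a cube \(R\) of level zero, stop at the maximal cubes where \(\omega(Q)/\omega(R)\) leaves \([1/T,T]\). By the \(A_\infty\) property, for large \(T\) these have total measure at most \(|R|/2\). Restart from each of them. This divides the cubes into trees, whose tops are packed.

In a tree with top \(R\), every cube satisfies
\[ \int_{20Q}|Df|^2\le C\omega(R)^2|Q|. \]
Fix \(0<\beta'\le\beta_0\). By equicontinuity, \(\beta(Q)>\beta'\) implies a definite lower bound for the normalized \(L^2(10Q)\) distance from \(f\) to the affine maps. Dorronsoro's estimate \cite{Dor},
\[ \sum_{Q\subset Q_0}\ell(Q)^{-2}\inf_{A\text{ affine}}\int_{10Q}|f-A|^2\le C\int_{20Q_0}|Df|^2, \]
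shows that these cubes are packed within the tree.

Next, within the tree, stop whenever the mean of \(Df\) over a cube differs by more than \(\beta'\omega(R)\) from its mean over the previous stopping cube. These cubes are packed by orthogonality of martingale differences. Since the tops are packed, both families remain packed when all trees are taken together.

A nonstandard cube of level \(k+1\) lies within \(3b\ell_k\) of a bad cube of level \(k\), or of the boundary of a nonstandard cube of level \(k\). By the choice of \(b\), the nonstandard cubes arising in this way from a given cube \(Q\), at \(i\) levels below it, have total measure at most \(C2^{-i}|Q|\). They lie within \(\ell(Q)\) of \(Q\). In a given ball, each nonstandard cube arises from a nearby bad cube no larger than the ball, or from one of boundedly many cubes of the size of the ball. So the nonstandard cubes are packed too.

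Let \(\cS\) consist of the tops, the stopping cubes, the nonstandard cubes and the cubes with \(\beta(Q)>\beta'\). Suppose the cubes containing \(x\) avoid \(\cS\) over the range in (3). The case \(s'>2s_0\) is trivial. Otherwise, only Step 2 acts near \(x\) over that range, so each \(Df_t(x)\) is a convex combination of two consecutive \(D\bar f_k(x)\). These are within \(C\beta'\omega(R)\) of the means of \(Df\) over the corresponding cubes, and the means differ from one another by at most \(2\beta'\omega(R)\). Taking \(\beta'\) small proves the inequality in (3).

Almost every point lies in only finitely many cubes of \(\cS\). So \(Df_s\to Df\) almost everywhere, by Lebesgue differentiation. \qed

\section{Local factorization}\label{sec:local}

\begin{theorem}\label{local}
There is \(K'=K'(n,K)\), tending to \(1\) with \(K\), and for each \(\epsilon>0\) an integer \(r=r(n,K,\epsilon)\), as follows. For every \(a>0\) there is \(\eta>0\) such that each \(K\)-quasiconformal embedding \(f\colon B_4\to\R^n\) with \(\disp(f)\le\eta\) is the end of an \(\epsilon\)-chain \(G_0,\dots,G_r=f\) for which:
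\begin{itemize}
\item every \(G_i\) equals \(f\) off \(B_2\);
\item \(K(G_0)\le K'\) and \(\disp(G_0)\le a\);
\item \(G_0\) fixes \(B_1\) pointwise, and fixes every \(x\) such that \(f\) is the identity on \(B(x,a)\).
\end{itemize}
\end{theorem}

We use the family \(f_s\) of Proposition~\ref{scales}. The number \(s_0\) is chosen at the very end, and no other constant depends on it.

\subsection{Smoothing at a variable scale}

Let \(\sigma\ge0\) be \(\kappa'\)-Lipschitz and vanish off \(B_2\), with \(\kappa'\) small. A partition of unity at scale \(\sigma\) gives a function \(\bar\sigma\), smooth on \(\{\sigma>0\}\), with
\[ |\bar\sigma/\sigma-1|+|D\bar\sigma|+\sigma|D^2\bar\sigma|\le C\kappa'. \]
Define \(f^\sigma(x)=f_{\bar\sigma(x)}(x)\) where \(\sigma>0\), and \(f^\sigma=f\) elsewhere. On \(\{\sigma>0\}\),
\begin{equation}\label{variable}
Df^\sigma(x)=Df_{\sigma(x)}(x)\bigl(I+O(\kappa')\bigr),\qquad |D^2f^\sigma|\le C|Df^\sigma|/\sigma.
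\end{equation}

The map \(f^{-1}f^\sigma\) moves \(x\) by at most \(C\kappa'\dist(x,\{\sigma=0\})\). On each component of \(\{\sigma>0\}\), it is therefore a proper, orientation preserving local homeomorphism of degree one, and so a homeomorphism. At points of \(\{\sigma=0\}\), the same displacement bound and quasisymmetry bound the linear dilatation of \(f^\sigma\). Thus \(f^\sigma\) is quasiconformal. Its structure takes values in \(\cC_D\), for some \(D=D(n,K)\) which we now fix.

For a small \(\kappa\), chosen below, and open \(U\subset B_2\), write
\[ f_U=f^{\kappa\rho_U},\qquad \mu_U=\mu_{f_U},\qquad \mu_*=\mu_{B_2}. \]

\subsection{Reduction to a thin set}

\begin{lemma}\label{block}
For each \(\delta'>0\) there are \(\kappa>0\) and \(L\ge1\), and for each \(\theta>0\) an integer \(m\), as follows. For every open \(U\subset B_2\), all normalized convex combinations of \(\mu_*\) and \(\mu_U\) are \(L\)-regular on \(U\). There are an open set \(E\subset U\) and homeomorphisms
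\[ h_0=\id,\ h_1,\ \dots,\ h_m=f_U^{-1}f_E, \]
supported in \(U\) and with \(\log K(h_i)\le2D\), such that:
\begin{enumerate}
\item \(\Delta(h_i^*\tau,h_{i+1}^*\tau)\le\delta'\) almost everywhere on \(U\), for \(\tau=\mu_*\) and for \(\tau=\mu_U\);
\item each \(h_i(E)\) is \(\theta\)-thin in \(U\);
\item if a structure \(h_i(E)\to\cC_{3D+1}\) is \(1\)-regular, its pullback by \(h_i\) is \(L\)-regular on \(E\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(\alpha\) be small in terms of \(\delta'\), and take \(\cS\) from Proposition~\ref{scales}. Put \(\Lambda=\lambda^3/\alpha\), and choose \(\kappa\) with \(10\Lambda\kappa\le\alpha\). The regularity of \(\mu_*\) and \(\mu_U\) follows from \eqref{variable}.

For a cube \(Q\), let \(T_Q(x)=(\ell(Q)-10\kappa\dist(x,Q))_+\). Starting with \(\sigma_0=\kappa\rho_U\), define
\begin{align*}
\cS_{j+1}&=\{Q\in\cS:\ell(Q)<\sigma_j(x)\text{ for some }x\in Q\},\\
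\sigma_{j+1}&=\min\Bigl(\sigma_j,\ \sup_{Q\in\cS_{j+1}}T_Q\Bigr),
\end{align*}
with an empty supremum equal to zero. These functions are \(10\kappa\)-Lipschitz. No cube of \(\cS\) containing \(x\) has side strictly between \(\sigma_{j+1}(x)\) and \(\sigma_j(x)\).

Put \(E=\{\sigma_q>0\}\), with \(q\) large. For \(x\in E\), tracing the definition backwards gives \(q\) cubes of \(\cS_1\) with distinct sides, each within \(\ell(Q)/(5\kappa)\) of \(x\). The cubes that occur in this way for \(x\in B(y,\rho_U(y)/2)\) lie in \(B(y,C\rho_U(y))\). By packing and Chebyshev's inequality, \(E\) is \(CC_\alpha\kappa^{-n}/q\)-thin in \(U\).

We pass from \(\sigma_j\) to \(\sigma_{j+1}\) in three stages. Let \(\sigma'=\max(\sigma_j/\Lambda,\sigma_{j+1})\).
\begin{itemize}
\item Run through \(\max(\Lambda^{-t}\sigma_j,\sigma_{j+1})\), as \(t\) increases from \(0\) to \(1\).
\item Jump from \(\sigma'\) to \(\min(\sigma',\Lambda\sigma_{j+1})\).
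\item Run through \(\min(\sigma',\Lambda^t\sigma_{j+1})\), as \(t\) decreases from \(1\) to \(0\).
\end{itemize}
After reaching \(\sigma_q\), continue through \(\Lambda^{-t}\sigma_q\), \(0\le t\le1\). Use discrete steps of \(t\) that change \(\Lambda^t\) by a factor of at most \(1+\alpha\). Finally, replace every function by its maximum with \(\kappa\rho_E\).

This gives a list of \(\alpha\)-Lipschitz functions, decreasing from \(\kappa\rho_U\) to \(\kappa\rho_E\), whose length depends only on \(\alpha\) and \(q\). Let \(F_0,\dots,F_m\) be the corresponding maps \(f^\sigma\), and put \(h_i=f_U^{-1}F_i\).

At any point, consecutive scales \(s\ge s'\) satisfy one of two alternatives. Either \(s\le(1+\alpha)s'\), or \(s\le\alpha\sigma_0\) and Proposition~\ref{scales}(3) applies. When \(s'=0\), we use its limiting form. In both cases, almost everywhere on \(U\),
\[ |DF_i^{-1}DF_{i+1}-I|\le C\alpha,\qquad |F_i(x)-F_{i+1}(x)|\le o(1)\diam f(B(x,\sigma_0(x))), \]
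where \(o(1)\to0\) with \(\alpha\).

Now \(h_i^*\tau=F_i^*\tilde\tau\), where \(\tilde\tau=(f_U^{-1})^*\tau\). For \(\tau=\mu_U\), the structure \(\tilde\tau\) is constant. For \(\tau=\mu_*\), \eqref{variable} shows that its Lipschitz constant on \(f(B(x,C\sigma_0(x)))\) is at most \(C'/\diam f(B(x,\sigma_0(x)))\), with \(C'\) independent of \(\kappa\) and \(\alpha\). This proves (1) for small \(\alpha\).

The \(h_i\) are uniformly quasiconformal and preserve \(U\). So (2) follows, for large \(q\), from quasisymmetry and the \(A_\infty\) property.

For (3), the floor \(\kappa\rho_E\) gives \(|D^2F_i|\le C|DF_i|/(\kappa\rho_E)\) on \(E\). With quasisymmetry, this makes \(|DF_i|\rho_E\) comparable to \(\rho_{F_i(E)}\circ F_i\), with constants depending on \(\kappa\). The corresponding estimates hold for \(f_U\) on \(U\), and hence for its inverse. By the chain rule,
\[ |D^2h_i|\le C_\kappa|Dh_i|/\rho_E,\qquad |Dh_i|\rho_E\le C_\kappa\,\rho_{h_i(E)}\circ h_i. \]
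These give (3), with \(L\) independent of \(\theta\).
\end{proof}

We may always increase \(m\) by repeating a map.

\subsection{Proof of Theorem~\ref{local}}

Assume \(\epsilon<1\), and choose constants in the following order.
\begin{itemize}
\item Put \(\delta=\epsilon/(20n)\), and take \(A_0\) from Proposition~\ref{steer} for \(3D+1\) and \(\delta\).
\item Put \(\delta'=\delta/A_0\), and take \(\kappa,L\) from Lemma~\ref{block}.
\item Take \(\theta\) so small that a \(\theta\)-thin set \(E\subset U\) has \(|E|\le|U|/2\), and that \(L\)-regular structures on \(U\) are \(1\)-regular on \(E\). Require also, using Lemma~\ref{between}, that there is an intermediate set \(V\) for which Proposition~\ref{steer} applies to both \(V\subset U\) and \(E\subset V\).
\item Take \(m\) from Lemma~\ref{block}, and large enough for the next definition.
\end{itemize}

For \(U\subset B_2\), define \emph{target structures} \(\tau_0,\dots,\tau_{3m}\) on \(U\). They equal \(\mu_*\) for \(i\le m\), equal \(\mu_U\) for \(i\ge2m\), and interpolate by normalized convex combinations in between. For large \(m\), consecutive ones are within \(\delta'\).

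We construct open sets \(B_2=U_0\supset U_1\supset\cdots\). For each \(U=U_j\), we construct maps \(G_0=f_{B_2},G_1,\dots,G_{3m}=f_U\), equal to \(f\) off \(B_2\), with structures \(\mu_i=\mu_{G_i}\). We also construct auxiliary structures \(\nu_i\colon U\to\cC_{3D}\). They satisfy:
\begin{enumerate}
\item[(I)] \(\Delta(\mu_i,\mu_{i+1})\le\epsilon\) almost everywhere off \(U\).
\item[(II)] On \(U\), the \(\mu_i\) and \(\nu_i\) are \(L\)-regular, \(\Delta(\mu_i,\nu_i)\le\delta\), and \(\Delta(\nu_i,\nu_{i+1})\le\delta'\). Also \(\nu_i=\mu_i=\tau_i\) for \(i=0,3m\).
\item[(III)] \(\nu_i=\tau_i\) for all \(i\) in a designated block \(\mathcal I\), which is either \([0,m]\) or \([2m,3m]\).
\end{enumerate}
Initially, all \(G_i\) equal \(f_{B_2}\), and all \(\nu_i\) equal \(\mu_*\).

The inductive step uses the block \(\mathcal I\) to insert the maps of Lemma~\ref{block}, while it returns all other indices to their targets. Take \(E\) and \(h_0,\dots,h_m\) from that lemma. Define
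\[ t(i)=\min(i,m)\ \text{ if }\mathcal I=[0,m],\qquad t(i)=\max(i-2m,0)\ \text{ if }\mathcal I=[2m,3m]. \]
Off \(\mathcal I\), the function \(t\) has a constant value \(t_*\). Put \(E_*=h_{t_*}(E)\), and choose an intermediate set \(E_*\subset V\subset U\). For \(i\notin\mathcal I\), let
\begin{align*}
\psi_i&=\psi[\nu_i,\tau_i]&&\text{for the pair }V\subset U,\\
\psi_i'&=\psi[\psi_i^*\mu_i,\tau_i]&&\text{for the pair }E_*\subset V.
\end{align*}
The second map is defined because \(\psi_i^*\mu_i\) is \(1\)-regular on \(V\), and within \(2\delta\) of \(\tau_i\) there. For \(i\in\mathcal I\), let both maps be the identity. By (III), the formula \(\psi_i=\psi[\nu_i,\tau_i]\) then holds for every \(i\). The new data, on the set \(E\), are
\[ G_i'=G_i\circ\psi_i\circ\psi_i'\circ h_{t(i)},\qquad \nu_i'=h_{t(i)}^*\tau_i. \]
Proposition~\ref{steer}(5) gives \(G_0'=f_{B_2}\) and \(G_{3m}'=f_E\).

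We check (I). Nothing has changed off \(U\), so it suffices to work on \(U\). If \(i\) and \(i+1\) both belong to \(\mathcal I\), then \(\nu_i=\nu_{i+1}\) is \(\mu_*\) or \(\mu_U\). By Lemma~\ref{block}(1), the new structures are within \(2\delta+\delta'\). Otherwise \(t(i)=t(i+1)\), and we may compare before pulling back by \(h_{t(i)}\). By (II) and Proposition~\ref{steer}(3),
\[ \Delta(\psi_i^*\mu_i,\psi_{i+1}^*\mu_{i+1})\le2\delta+(2A_0\delta'+\delta)=5\delta. \]
The map \(\psi_i'\) changes the structure only on \(V\), and there by at most \((2n+3)\delta\), by Proposition~\ref{steer}(2). The total is at most \((4n+11)\delta\le\epsilon\).

We check (II). For every \(i\), the structure of \(G_i\psi_i\psi_i'\) is \(1\)-regular on \(h_{t(i)}(E)\), and within \(\delta\) of \(\tau_i\) there. For \(i\notin\mathcal I\), this is Proposition~\ref{steer}(1) and (4). For \(i\in\mathcal I\), it follows from (II), (III) and thinness. The structure \(\tau_i\) is also \(1\)-regular there. Pulling back and using Lemma~\ref{block}(3) gives the required regularity and the bound \(\delta\). The \(\nu_i'\) take values in \(\cC_{3D}\). Consecutive ones are within \(\delta'\), by Lemma~\ref{block}(1) inside \(\mathcal I\) and by the choice of the targets outside it.

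Finally, (III) now holds for the opposite block. If \(\mathcal I=[2m,3m]\), then \(\nu_i'=\mu_*\) for \(i\le m\). If \(\mathcal I=[0,m]\), then \(\nu_i'=h_m^*\mu_U=\mu_E\) for \(i\ge2m\). Put \(U_{j+1}=E\) and continue.

By (I) and (II), every stage is an \(\epsilon\)-chain of length \(3m\) starting at \(f_{B_2}\). So all the maps are uniformly quasiconformal, and along a subsequence of stages each \(G_i\) converges to a quasiconformal map. Off \(U_j\), the limit equals the map of stage \(j\), and so has the same structure almost everywhere there. Since \(|U_j|\to0\), the limits form an \(\epsilon\)-chain from \(f_{B_2}\) to \(f\).

Choose \(s_0\) much smaller than \(\kappa\) and \(a\), and put \(\eta=\eta_0s_0\). The assertions about \(G_0=f_{B_2}\) follow from Proposition~\ref{scales} and \eqref{variable}, where \(\kappa\) may be taken as small as we like. \qed

\section{Factorization on manifolds}\label{sec:global}

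\subsection{Small charts}

Let \(f\colon M\to N\) be quasiconformal. We may choose a smooth positive function \(\rho\) on \(M\), smaller than any prescribed positive continuous function and with arbitrarily small gradient. Choose it so that a large multiple of \(B(x,\rho(x))\), and its image under \(f\), lie in normal coordinate charts whose rescaled metrics are as close to Euclidean in \(C^3\) as we wish.

A maximal net at scale \(\rho\) then gives charts as in Section~\ref{colors}, with a number of colors \(c\) depending only on \(n\). We say that \(f\) is \emph{finely approximated} by a class of maps \(g\) if \(\dist(g^{-1}f(x),x)\) can be made smaller than any positive continuous function.

\subsection{Approximation by diffeomorphisms}

\begin{lemma}\label{near}
For each \(n\ge3\) and \(K_*>1\), there is \(K>1\) such that every \(K\)-quasiconformal homeomorphism of Riemannian \(n\)-manifolds is isotopic to a diffeomorphism, and is finely approximated by \(K_*\)-quasiconformal diffeomorphisms.
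\end{lemma}

\begin{proof}
For \(0<t\le1\), let \(g_t(x)\) be the Riemannian center of mass of the image under \(f\circ\exp_x\) of a radial mollifier of radius \(t\rho(x)\) on \(T_xM\); see \cite{Kar}. This is smooth in \(x\), since \(x\) enters only through a smooth kernel.

Rescale the source by \(t\rho(x)\) and normalize the target. If \(K\) is close to \(1\), then \(f\) is uniformly close to a similarity on a fixed large ball. The metrics are nearly Euclidean and the radius is nearly constant, so \(g_t\) is \(C^1\)-close to that similarity on a ball of fixed size. Thus \(g_t\) is a local diffeomorphism of dilatation at most \(K_*\), and \(f^{-1}g_t\) moves \(x\) by a small fraction of \(t\rho(x)\).

Two points with the same image lie in one such ball, so \(g_t\) is injective. The displacement bound makes \(f^{-1}g_t\) proper, so it maps each component of \(M\) onto itself. Putting \(g_0=f\) gives the isotopy.
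\end{proof}

\begin{lemma}\label{uniform}
Let \(n\ne4\). A \(K\)-quasiconformal homeomorphism isotopic to a diffeomorphism is finely approximated by \(K_2\)-quasiconformal diffeomorphisms, where \(K_2\) depends only on \(n\) and \(K\).
\end{lemma}

\begin{proof}
By Theorem~\ref{KS}, or its three-dimensional version, the map is finely approximated by diffeomorphisms. Apply Section~\ref{colors} to a sufficiently close one, in charts at scale \(\rho\). The result is \(L_1\)-bounded in every chart, with \(L_1\) independent of \(\rho\). Its displacement is at most a small multiple of \(\rho\).
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Clearly (a) implies (b). For \(K_0\) close to \(1\), Lemma~\ref{near} shows that (b) implies (c), since compositions of maps satisfying (c) satisfy it too. It remains to factor \(f\) in two cases:
\begin{itemize}
\item \(n\ne4\) and \(f\) satisfies (c);
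\item \(n=4\) and \(K(f)\le K_0\).
\end{itemize}
By Lemma~\ref{uniform} or Lemma~\ref{near}, we can write \(f=g\circ u\). Here \(g\) is a diffeomorphism with dilatation bounded in terms of \(n\) and \(K(f)\), and \(u\colon M\to M\) is as finely close to the identity as we wish. The dilatation of \(u\) is therefore bounded independently of how close it is. In the second case, that bound tends to \(1\) with \(K_0\).

The diffeomorphism \(g\) is easily factored. Write the pullback of the metric of \(N\) as \(\langle A\,\cdot,\cdot\rangle_M\), and consider the smooth metrics \(\langle A^{i/k}\,\cdot,\cdot\rangle_M\), \(0\le i\le k\). The identity maps between consecutive ones have dilatation at most \(K(g)^{1/k}\).

To factor \(u\), use small charts with \(c\) colors. Apply Theorem~\ref{local} simultaneously in all charts of the first color. This joins \(u\), by a chain of bounded length, to a map that is the identity on their balls \(B_1\). Repeat with each further color. At every step, the region where the map is already the identity shrinks by at most \(Ca\) in chart units. For small \(a\), the map is the identity everywhere after \(c\) steps.

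The successive dilatation bounds are obtained by iterating the function \(K'\) of Theorem~\ref{local} \(c\) times, allowing for arbitrarily small chart errors. They do not depend on the displacements. In dimension four, choose \(K_0\) so that all of them are at most \(K_1\). Once these bounds are fixed, the displacement thresholds are chosen backwards through the colors, and then \(g\) is chosen to meet the first threshold.

The quotients in the resulting chain are self-maps of \(M\), of dilatation at most \(e^\epsilon\) times the chart errors. Their number depends only on \(n\), \(K(f)\) and \(\epsilon\). Taking \(\epsilon\) and the chart errors small completes the proof. \qed

\subsection{A fixed metric}

Suppose \(M=N\) is closed, \(n\ne4\), and \(f\) is isotopic to the identity. Then all the factors can be taken to be self-maps of the given Riemannian manifold.

Indeed, \(f\) is a finite product of homeomorphisms supported in balls \cite{EK}. By Lemma~\ref{approx}, it is a limit of diffeomorphisms smoothly isotopic to the identity. The modifications in Lemma~\ref{uniform} preserve this property. So \(g\) is a product of diffeomorphisms \(C^1\)-close to the identity, and no change of metric is needed. The number of these factors of \(g\) is not controlled.

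\begin{thebibliography}{99}

\bibitem{Ahl} L. V. Ahlfors, \emph{Lectures on quasiconformal mappings}, Van Nostrand, 1966.

\bibitem{Cerf68} J. Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de dimension trois \((\Gamma_4=0)\)}, Lecture Notes in Math. 53, Springer, 1968.

\bibitem{Cerf70} J. Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES 39 (1970), 5--173.

\bibitem{DRS} G. C. David, M. Romney and R. Schul, \emph{Factorization and piecewise affine approximation of bi-Lipschitz mappings on large sets}, arXiv:2409.05825.

\bibitem{DMM} L. De Masi and A. Marchese, \emph{Lipschitz solvability of prescribed Jacobian and divergence for singular measures}, arXiv:2603.28912.

\bibitem{DPR} G. De Philippis and F. Rindler, \emph{On the structure of \(\mathcal A\)-free measures and applications}, Ann. of Math. 184 (2016), 1017--1039.

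\bibitem{Dor} J. R. Dorronsoro, \emph{A characterization of potential spaces}, Proc. Amer. Math. Soc. 95 (1985), 21--31.

\bibitem{EK} R. D. Edwards and R. C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971), 63--88.

\bibitem{FM} A. Fletcher and V. Markovic, \emph{Decomposing diffeomorphisms of the sphere}, Bull. Lond. Math. Soc. 44 (2012), 599--609.

\bibitem{FV} A. Fletcher and V. Vellis, \emph{Decomposing multitwists}, arXiv:2106.00054.

\bibitem{Geh67} F. W. Gehring, \emph{Extension theorems for quasiconformal mappings in \(n\)-space}, J. Analyse Math. 19 (1967), 149--169.

\bibitem{Geh73} F. W. Gehring, \emph{The \(L^p\)-integrability of the partial derivatives of a quasiconformal mapping}, Acta Math. 130 (1973), 265--277.

\bibitem{Geh87} F. W. Gehring, \emph{Topics in quasiconformal mappings}, Proc. ICM (Berkeley, 1986), Amer. Math. Soc., 1987, 62--80.

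\bibitem{GMP} F. W. Gehring, G. J. Martin and B. P. Palka, \emph{An introduction to the theory of higher-dimensional quasiconformal mappings}, Amer. Math. Soc., 2017.

\bibitem{Ham} A. J. S. Hamilton, \emph{The triangulation of \(3\)-manifolds}, Quart. J. Math. Oxford 27 (1976), 63--70.

\bibitem{HL} Z. He and J. Liu, \emph{Factoring the higher dimensional quasiconformal mappings}, Trans. Amer. Math. Soc. 372 (2019), 5341--5353.

\bibitem{Iwa} T. Iwaniec, \emph{The failure of lower semicontinuity for the linear dilatation}, Bull. London Math. Soc. 30 (1998), 55--61.

\bibitem{Kar} H. Karcher, \emph{Riemannian center of mass and mollifier smoothing}, Comm. Pure Appl. Math. 30 (1977), 509--541.

\bibitem{KM} M. A. Kervaire and J. W. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. 77 (1963), 504--537.

\bibitem{KS} R. C. Kirby and L. C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, Princeton, 1977.

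\bibitem{Kui} N. H. Kuiper, \emph{On \(C^1\)-isometric imbeddings I, II}, Indag. Math. 17 (1955), 545--556, 683--689.

\bibitem{McM} B. B. McMillan, \emph{Indecomposable quasiconformal maps of manifolds}, arXiv:2605.21894.

\bibitem{Moi} E. E. Moise, \emph{Affine structures in \(3\)-manifolds IV}, Ann. of Math. 55 (1952), 215--222.

\bibitem{Mul} S. M\"uller, \emph{Uniform approximation of homeomorphisms by diffeomorphisms}, arXiv:0901.1002.

\bibitem{Mun} J. Munkres, \emph{Obstructions to the smoothing of piecewise-differentiable homeomorphisms}, Ann. of Math. 72 (1960), 521--554.

\bibitem{Shi} Y. Shikata, \emph{On a distance function on the set of differentiable structures}, Osaka J. Math. 3 (1966), 65--79.

\bibitem{Slu} K. Slutsky, \emph{The Borel Ruziewicz problem}, arXiv:2611.24066.

\bibitem{Sul} D. Sullivan, \emph{Hyperbolic geometry and homeomorphisms}, Geometric topology (Athens, Ga., 1977), Academic Press, 1979, 543--555.

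\bibitem{TV81} P. Tukia and J. V\"ais\"al\"a, \emph{Lipschitz and quasiconformal approximation and extension}, Ann. Acad. Sci. Fenn. Ser. A I Math. 6 (1981), 303--342.

\bibitem{TV82} P. Tukia and J. V\"ais\"al\"a, \emph{Quasiconformal extension from dimension \(n\) to \(n+1\)}, Ann. of Math. 115 (1982), 331--348.

\end{thebibliography}

\end{document}
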